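\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,theorem,latexsym}

\newtheorem{thm}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
{\theorembodyfont{\rmfamily} \newtheorem{rem}[theo]{Remark}}
{\theorembodyfont{\rmfamily} \newtheorem{ex}[theo]{Example}}
\numberwithin{equation}{section}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\bbc}{{\mathbb C}}
\newcommand{\bbq}{{\mathbb Q}}
\newcommand{\bbz}{{\mathbb Z}}
\newcommand{\bbp}{{\mathbb P}}
\newcommand{\bbh}{{\mathbb H}}
\newcommand{\bbv}{{\mathbb V}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cY}{{\mathcal Y}}

\begin{document}

\title{Nonabelian semiregularity}
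\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a non-abelian counterpart of Bloch's semiregularity theorem. A Calabi--Yau fibration with nodal or semistable singular fibers follows a deformation of its base curve if and only if one irreducible complex summand of its cohomology remains of type $(p,p)$. The same holds for cyclic covers attached to hypersurfaces of general type. As a consequence the non-abelian variational Hodge conjecture holds for these local systems, in every weight.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the question whether a local system of geometric origin keeps this property when it is transported by the non-abelian Gauss--Manin connection. The model for our answer is a theorem of Bloch on cohomology classes, which we recall first.

\subsection{Abelian semiregularity}

Let $f:X\to S$ be a smooth projective family and let $Z\subset X_o$ be a subvariety of codimension $p$. If $Z$ moves with $X_o$, then the parallel transport of its class stays of type $(p,p)$. The converse is false, and the gap between the two conditions is where Weil suggested looking for counterexamples to the Hodge conjecture (see \cite[Section 1.1]{KP}). Bloch found a condition that closes the gap.

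\bigskip
\noindent
{\bf Theorem (\cite{Bl})} {\em Let $Z$ be a local complete intersection for which the semiregularity map $H^1(Z,N_{Z/X_o})\to H^{p+1}(X_o,\Omega^{p-1})$ is injective. If the class of $Z$ stays of type $(p,p)$ along a smooth germ in $S$, then $Z$ deforms along that germ.}

\bigskip
\noindent
In non-abelian cohomology the classes are local systems and the $(p,p)$ classes are those underlying complex variations of Hodge structure. The algebraic classes are the local systems {\em of geometric origin}. These are the ones that occur, over a dense Zariski open set, as direct summands in the cohomology of a smooth projective family. Simpson conjectured that all integral $(p,p)$ classes are algebraic \cite[Conjecture 12.4]{Si}. The basic fact about their behavior in families is due to Katzarkov and Pantev.

\bigskip
\noindent
{\bf Theorem (\cite{KP})} {\em Over a projective base, an algebraic horizontal family of local systems which is of type $(p,p)$ at one point is of type $(p,p)$ at all points.}

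\bigskip
\noindent
Jost and Zuo obtained related results, and Esnault and Kerz \cite{EK} treat open bases and fibers. The same statement with ``of geometric origin'' in place of ``of type $(p,p)$'' is the {\em non-abelian variational Hodge conjecture}, formulated by Lam and Litt in \cite[Conjecture 14.2.1]{LL}.

The conjecture holds for local systems that come from abelian schemes, because an abelian scheme can be rebuilt from its periods (compare \cite{Gr}). The results of \cite{Ka,CS,LS} on Simpson's conjecture likewise end in a reduction to finite monodromy or to weight one. In higher weight no construction of a variety from its periods is known, so we try instead to deform the variety we are given. Extension theorems for smooth families under positivity hypotheses appear in \cite{Li}. The paper \cite{BD} studies a different deformation problem, in which the total space of the fibration is Calabi--Yau.

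\subsection{Statement of the main theorems}

We will work with the following families.

\begin{defi}\label{def-cy}
A {\em Calabi--Yau fibration} is a surjective morphism $g:Y\to C$ from a smooth projective variety to a smooth curve, with connected fibers of dimension $n\geq 3$, together with a finite group $G$ acting on $Y$ over $C$ and a character $\chi$ of $G$. These data are required to be of one of two types.
\begin{itemize}
\item[(I)] The group $G$ is trivial and $\omega_Y$ is pulled back from $C$. The smooth fibers satisfy $H^i(\cO)=0$ for $0<i<n$. Each singular fiber either has only ordinary double points or is a reduced divisor with simple normal crossings.
\item[(II)] $Y=\{y^d=\sigma\}$ is the cyclic cover of a smooth projective family $W\to C$ of Fano manifolds, defined by a section $\sigma$ of $M^d$ for a line bundle $M$. The divisor $\{\sigma=0\}$ is smooth, and its fibers over $C$ are divisors with at most ordinary double points. For some $j$ prime to $d$, with $0<j<d$, the bundle $M^j\otimes\omega_{W/C}$ is trivial on the fibers. We assume $d\geq 3$ and $n/2-j/d\geq 1$. The group $G$ is the covering group, and $\chi$ is the character of the relative $n$-form $\Omega/y^j$, where $\Omega$ trivializes $M^j\otimes\omega_{W/C}$.
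\end{itemize}
\end{defi}

The inequality in (II) is automatic for $n\geq 4$. The fibers of type (II) are usually of general type. It is the pair $(W,\frac jd\{\sigma=0\})$ which is Calabi--Yau over $C$.

Let $D\subset C$ be a finite set containing the critical values of $g$, and put $U=C\setminus D$. Let $H$ be the $\chi$-eigenspace of $R^ng_*\bbc$ on $U$. The Hodge bundle $H^{n,0}$ has rank one. The smallest complex sub-local system $V\subset H$ containing it is irreducible (Section~\ref{ssec-principal}). We call $V$ the {\em principal local system} of $g$.

Now deform $(C,D)$ over a disk $T$. We say that $V$ {\em remains of type $(p,p)$} if its Hodge filtration extends, Griffiths transversally and regularly along $D$, to the formal isomonodromic deformation. Definition~\ref{def-admissible} makes this precise.

\begin{thm}\label{thm-semireg}
Let $g:Y\to C$ be a Calabi--Yau fibration with principal local system $V$, and let $(\cC,\cD)\to T$ be a deformation of $(C,D)$ over a disk. The following are equivalent.
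\begin{itemize}
\item[(1)] $V$ remains of type $(p,p)$ along $T$.
\item[(2)] After shrinking $T$, the morphism $g$ extends to a flat projective $G$-equivariant morphism $\cY\to\cC$ which is smooth over $\cC\setminus\cD$.
\end{itemize}
If they hold, then $V$ is of geometric origin on $\cC_s\setminus\cD_s$ for all small $s\in T$.
\end{thm}

Condition (1) involves no integral structure and no other summand of the cohomology. Nevertheless it forces all the other summands, including the Galois conjugates of $V$, to remain of type $(p,p)$.

The global consequence is the following.

\begin{thm}\label{thm-variational}
Let $S$ be a smooth connected quasi-projective variety. Let $X\subset\bbp^N\times S$ be smooth and projective over $S$ with connected fibers, let $B\subset X$ be a relative normal crossings divisor, and let $\bbv$ be a complex local system on $X\setminus B$.

Suppose that some fiber $X_o$ contains a smooth curve $C_o$, cut out transversally by hypersurfaces and transversal to $B_o$, with the following property. The pullback of $\bbv$ to some finite cover $C\to C_o$ agrees, on a dense open set, with the principal local system of a Calabi--Yau fibration over $C$.

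Then $\bbv_{|X_s\setminus B_s}$ is of geometric origin for every $s\in S$.
\end{thm}

If the fibers of $X$ are curves, then $C_o=X_o$. If $S$ is a point, Theorem~\ref{thm-variational} is a Lefschetz theorem: geometric origin passes from one curve to the ambient variety.

\begin{ex}
Let $n\geq 4$. Map a curve of any genus to the space of hypersurfaces of degree $m$ in $\bbp^n$, transversally to the discriminant. For $m=n+1$ the hypersurfaces form a fibration of type (I). For $m>n+1$ put $d=m/\gcd(m,n+1)$, and suppose that the degree of the curve is divisible by $d$. The $d$-fold cyclic covers of $\bbp^n$ then form a fibration of type (I) if $d=2$, and of type (II) otherwise. So the theorems apply to local systems of unbounded rank and Hodge level.
\end{ex}

\begin{rem}
(i) We do not prove the variational conjecture for all local systems of geometric origin. The Calabi--Yau condition is essential to the argument, and we do not know whether the restriction on the singular fibers can be dropped from Theorem~\ref{thm-variational}.

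\medskip\noindent
(ii) The reason for Theorem~\ref{thm-semireg} can be seen at first order when $g$ is smooth and $D=\emptyset$. The obstruction to following $\kappa\in H^1(C,T_C)$ with the variety $Y$ is the image of $\kappa$ in
\[
H^1(C,(R^1g_*T_{Y/C})^G)=H^1(C,\op{Hom}(H^{n,0},H^{n-1,1})).
\]
The obstruction to following $\kappa$ with the Hodge filtration gives a class with values in the degree $-1$ endomorphisms of the Higgs bundle of $V$. Restricting endomorphisms to the line $H^{n,0}$ carries the second class to the first. In this sense $g$ is automatically semiregular. Most of the work below goes into keeping this true to all orders and across the singular fibers.
\end{rem}

Section~\ref{sec-filtrations} collects what we need about infinitesimal deformations of Hodge filtrations. Section~\ref{sec-cy} describes Calabi--Yau fibrations near their singular fibers. Section~\ref{sec-main} proves Theorem~\ref{thm-semireg}, beginning with the smooth case, and then deduces Theorem~\ref{thm-variational}.

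\subsection{Notation and terminology}

We use the analytic topology. Let $s$ be a coordinate on $T$ and put $A_k=\bbc[s]/(s^{k+1})$. The restrictions of $\cC$, $\cD$ and $\cC\setminus\cD$ to $\op{Spec}A_k$ are $C_k$, $D_k$ and $U_k$. Near a point of $C$ we choose coordinates $(t,s)$ on $\cC$, with $\cD=\{t=0\}$ if the point lies in $D$. We write $\Delta$ for the $t$-disk, which we shrink freely, and $\Delta_k=\Delta\times\op{Spec}A_k$.

For a local system $L$ on $U$ put $\cL_k=L\otimes\cO_{U_k}$ and $\cL=\cL_0$. Differentiation gives commuting operators $\nabla_t:\cL_k\to\cL_k$ and $\nabla_s:\cL_{k+1}\to\cL_k$.

A {\em variation} on $U$ will mean a complex sub-variation of a polarizable integral variation of Hodge structure. Its Higgs bundle is $(E_L,\theta)$, where $E^p_L=F^p\cL/F^{p+1}\cL$.

Near a point of $D$, a substitution $t=u^e$ makes the monodromy unipotent. We denote by $\overline{\cL}$ Deligne's canonical extension to the $u$-disk, and put $\overline{\cL}_k=\overline{\cL}\otimes A_k$. A section of $\cL_k$ over the punctured disk lies in $\overline{\cL}_k$ exactly when it has {\em logarithmic growth}. This means that its periods are bounded on sectors by a power of $|\log|t||$. By Schmid's nilpotent orbit theorem \cite{Sc} the Hodge filtration extends to a filtration of $\overline{\cL}$ by subbundles. We write $\overline{E}_L$ for its associated graded.

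\section{Preliminaries on Hodge filtrations}\label{sec-filtrations}

\subsection{Admissible filtrations}

\begin{defi}\label{def-admissible}
Let $L$ be a variation. A filtration of $\cL_k$ by subbundles is {\em admissible} if it reduces to the Hodge filtration modulo $s$, satisfies $\nabla_tF^p\subset F^{p-1}$, and extends to a filtration of $\overline{\cL}_k$ by subbundles near every point of $D$. We say that $L$ {\em remains of type $(p,p)$ along $T$} if the $\cL_k$ carry compatible admissible filtrations for all $k$.
\end{defi}

This is a form of condition 5) in \cite[Theorem 1.1]{EK}. It is implied by the existence of an actual variation of Hodge structure on the total space.

\begin{lem}\label{lem-summand}
Let $K$ be a polarizable integral variation of Hodge structure on $\cC\setminus\cD$. Then every complex sub-variation $L$ of $K_{|U}$ remains of type $(p,p)$ along $T$.
\end{lem}
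{\bf Proof.} The filtrations on $K\otimes\cO_{U_k}$ are admissible by the nilpotent orbit theorem. Let $R$ be the endomorphism algebra of the local system $K_\bbc$. The theorem of the fixed part \cite[Theorem 7.22]{Sc}, applied on each curve $\cC_s\setminus\cD_s$, makes $R$ a variation of Hodge structure on $T$. So $F^0(R\otimes\cO_T)$ is a bundle of subalgebras.

The orthogonal projector $\pi$ onto $L$ lies in the fiber of this bundle at $0$. Lift it to an idempotent $\pi(s)\in F^0(R[[s]])$. The element $c=\pi(s)\pi+(1-\pi(s))(1-\pi)$ is congruent to $1$ modulo $s$ and satisfies $c\pi=\pi(s)c$. It commutes with $\nabla_t$ and preserves canonical extensions. Hence $c^{-1}\pi(s)F^\bullet$ is an admissible filtration of $\cL_k$ for each $k$. \hfill $\Box$

\bigskip

Call a map $E_L\to E_{L'}$ {\em regular} at a point of $D$ if it extends there to a map $\overline{E}_L\to\overline{E}_{L'}$. The next lemma is familiar from the rigidity theory of period maps (compare \cite{Pe}).

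\begin{lem}\label{lem-flat}
Let $L,L'$ be complex sub-variations of a polarizable integral variation $K$ on $U$. Let $\varphi:E_L\to E_{L'}$ be a holomorphic map of degree $-r$ which commutes with $\theta$ and is regular along $D$. Then $\varphi$, viewed as a map of $C^\infty$ bundles through the Hodge decomposition, is a morphism of local systems.
\end{lem}
{\bf Proof.} Extend $\varphi$ by zero on the orthogonal complement of $L$. Pass to a finite cover $C'\to C$ on which the local monodromies are unipotent, and let $U'$ be the preimage of $U$. Then $\varphi$ is a class in $\bbh^0$ of $\op{gr}_F^{-r}$ of the logarithmic de Rham complex of $\op{End}K$.

The Hodge spectral sequence of this complex degenerates at $E_1$ \cite{Zu}. So $\varphi$ is the class of a flat section of $F^{-r}\op{End}K$ on $U'$. By the theorem of the fixed part, the $(-r,r)$ component of that section is flat. This component is $\varphi$. \hfill $\Box$

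\begin{lem}\label{lem-transversal}
If $L$ is irreducible, every admissible filtration of $\cL_{k+1}$ satisfies $\nabla_sF^p\cL_{k+1}\subset F^{p-1}\cL_k$.
\end{lem}
{\bf Proof.} By induction the inclusion holds modulo $s^k$. So $\nabla_s$ induces $s^k$ times a collection of $\cO_U$-linear maps $F^p\cL\to\cL/F^{p-1}\cL$. These are globally defined, since a change of $t$ alters $\nabla_s$ by a multiple of $\nabla_t$.

Suppose they are not all zero, and take the least $r\geq 2$ for which they all land in $F^{p-r}$. They induce a nonzero map $E_L\to E_L$ of degree $-r$. It commutes with $\theta$ because $[\nabla_s,\nabla_t]=0$. It is regular because $\nabla_s$ preserves the canonical extension. By Lemma~\ref{lem-flat} it is a nonzero nilpotent endomorphism of $L$, which contradicts Schur's lemma. \hfill $\Box$

\subsection{Comparing two filtrations}

The following lemma is local on $U$. Differentiating with respect to $s$ is the device behind the $T^1$-lifting method of Ran and Kawamata \cite{Kw}.

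\begin{lem}\label{lem-discrepancy}
Let $V\subset H$ be variations. Let $\cV_{k+1}$ and $\cH_{k+1}$ carry filtrations by subbundles which lift the Hodge filtrations and are transversal for both $\nabla_t$ and $\nabla_s$. Assume that $\cV_k\to\cH_k$ respects the filtrations. Then the maps $F^p\cV_{k+1}\to\cH_{k+1}/F^p\cH_{k+1}$ are induced by $s^{k+1}\varphi$, where
\[
\varphi:E_V\longrightarrow E_H
\]
has degree $-1$ and commutes with $\theta$. If both filtrations are admissible near a point of $D$, then $\varphi$ is regular there.
\end{lem}
{\bf Proof.} A section $v$ of $F^p\cV_{k+1}$ can be written locally as $v=h+s^{k+1}w$, with $h\in F^p\cH_{k+1}$ and $w\in\cH$. The class of $w$ modulo $F^p\cH$ depends only on $v$ modulo $s$, and does so linearly. In $\cH_k$ we have
\[
(k+1)s^kw=\nabla_sv-\nabla_sh\in F^{p-1}\cV_k+F^{p-1}\cH_k=F^{p-1}\cH_k .
\]
Hence $w\in F^{p-1}\cH$. Applying this also to $p+1$ shows that $v\mapsto w$ induces a map $\varphi:E^p_V\to E^{p-1}_H$.

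The equality $\nabla_tv=\nabla_th+s^{k+1}\nabla_tw$ gives $\varphi\theta=\theta\varphi$. In the admissible case the decomposition of $v$ can be made inside $\overline{\cH}_{k+1}$, which gives regularity. \hfill $\Box$

\bigskip

We call $\varphi$ the {\em discrepancy}. It vanishes exactly when $\cV_{k+1}\to\cH_{k+1}$ respects the filtrations.

\section{Calabi--Yau fibrations}\label{sec-cy}

Fix a Calabi--Yau fibration $g:Y\to C$. All deformations of $Y$ and of its fibers are understood to be $G$-equivariant.

\subsection{The principal local system}\label{ssec-principal}

\begin{lem}\label{lem-basic}
\begin{itemize}
\item[(a)] The $\chi$-part of $g_*\omega_{Y/C}$ is a line bundle. Let $\omega$ be a local generator. On the locus where $g$ is smooth, contraction with $\omega$ identifies the invariant part of $T_{Y/C}$ with the $\chi$-part of $\Omega^{n-1}_{Y/C}$, as sheaves on $Y/G$. In particular cup product gives an isomorphism
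\begin{equation}\label{eq-torelli}
(R^1g_*T_{Y/C})^G\cong\op{Hom}(E^n_H,E^{n-1}_H)\quad\text{on }U.
\end{equation}
\item[(b)] A smooth fiber has no nonzero invariant vector fields.
\item[(c)] A fiber with at most isolated singularities has a smooth Kuranishi space.
\item[(d)] $H^2(Y,\cO_Y)^G=0$.
\end{itemize}
\end{lem}
{\bf Proof.} In type (I), part (a) is clear, and (b) follows from $h^{n-1,0}=0$. Part (c) is the theorem of Bogomolov, Tian and Todorov for smooth fibers, and of Kawamata, Ran and Tian for nodal ones (see \cite{Kw} and \cite[Corollary 1.5]{FL}). The sheaves $R^ig_*\omega_Y$ are torsion free \cite{Ko1}. So $R^ig_*\cO_Y=0$ for $0<i<n$, which gives (d).

In type (II) put $Z=\{\sigma=0\}$. The invariant part of $T_{Y/C}$ is $T_{W/C}(-\log Z)$. The $\chi$-part of $\Omega^p_{Y/C}$ is $\Omega^p_{W/C}(\log Z)\otimes M^{j-d}$ \cite[Section 3]{EV}. For $p=n$ this bundle is trivial on the fibers, which gives (a). Part (b) follows from the logarithmic Akizuki--Nakano vanishing theorem, since $M$ is ample on the fibers.

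An equivariant deformation of a fiber $Y_x$ is a deformation of $(W_x,M,\sigma)$. It is unobstructed because $H^2(T_{W_x})$, $H^2(\cO_{W_x})$ and $H^1(W_x,M^d)$ vanish on a Fano manifold. Finally $H^2(Y,\cO_Y)^G=H^2(W,\cO_W)=0$. \hfill $\Box$

\bigskip

By Deligne's semisimplicity theorem \cite[1.12--1.13]{De2}, we have $H=\bigoplus V_i\otimes Q_i$ as a complex variation, with $V_i$ irreducible and $Q_i$ constant. The top Hodge bundle has rank one. So it lies in $V_i\otimes q$ for a single $i$ and a vector $q\in Q_i$ of pure type. Therefore the principal local system $V$ is an irreducible sub-variation of $H$, and $E^n_V=E^n_H$.

\subsection{Equisingular deformations}

Let $\Delta$ be a disk about a point of $D$ and put $Y_\Delta=g^{-1}(\Delta)$. A flat deformation $Y_k\to\Delta_k$ is {\em equisingular} if, locally on $Y_\Delta$, it is isomorphic over $\Delta_k$ to the product with $\op{Spec}A_k$. The following lemma is a version of a standard fact on logarithmic deformations (compare \cite{KN}).

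\begin{lem}\label{lem-admissible}
The Hodge filtration of an equisingular deformation is admissible.
\end{lem}
{\bf Proof.} Only the extension across the origin needs proof. Make the base change $t=u^e$, and let $\tilde g:\widetilde Y\to\Delta_u$ be a functorial logarithmic resolution of the total space and its central fiber \cite{Ko2}. The resolution is an isomorphism wherever $g$ is smooth, and vector fields that kill $u$ lift to it.

An equisingular deformation is glued from products by automorphisms $\exp(\sum s^i\xi_i)$, where the $\xi_i$ are vector fields killing $t$. It therefore induces a deformation $\widetilde Y_k$ of $\widetilde Y$ which is again locally a product.

Let $K_k$ be the logarithmic de Rham complex of $\widetilde Y_k$ relative to $\Delta_u\times\op{Spec}A_k$. Let $K'_k$ be the one relative to $\Delta_u$ alone. Locally $K_k=K_0\otimes A_k$ and $K'_k=K_0\otimes\Omega^\bullet_{A_k}$. The complex $\Omega^\bullet_{A_k}$ resolves $\bbc$. Hence the natural maps
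\[
K_0\otimes A_k\longleftarrow K'_k\otimes A_k\longrightarrow K_k
\]
are quasi-isomorphisms.

By Steenbrink \cite{St1,St2}, the sheaves $R^m\tilde g_*K_0$ are the canonical extensions of the cohomology of the fibers, and the sheaves $R^q\tilde g_*K_0^p$ are locally free. Thus $R^m\tilde g_*K_k=R^m\tilde g_*K_0\otimes A_k$ is free, and its rank is the sum of the logarithmic Hodge numbers of degree $m$ of the central fiber. Deligne's length count \cite[Th\'eor\`eme 5.5]{De1} now shows that the $R^q\tilde g_*K_k^p$ are free and that the Hodge spectral sequence degenerates. So the Hodge filtration extends by subbundles, and the same holds on the summand $H$. \hfill $\Box$

\subsection{Periods near an isolated singularity}

Assume that the fiber $Y_x$ over the center of $\Delta$ has isolated singularities, possibly none. Let $\mathcal K$ be its Kuranishi space. Near the $i$-th singular point the Kuranishi family has the form
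\[
z_0^2+\dots+z_n^2=\alpha_i\quad\text{in type (I)},\qquad
y^d+z_1^2+\dots+z_n^2=\alpha_i\quad\text{in type (II)},
\]
for a holomorphic function $\alpha_i$ on $\mathcal K$. The form $\omega$ extends over $\mathcal K$. Put
\[
\mu=\frac{n-1}{2}\quad\text{in type (I)},\qquad \mu=\frac n2-\frac jd\quad\text{in type (II)}.
\]
Then $\mu\geq1$, and $\mu$ is an integer only in type (I) with $n$ odd.

Each singular point contributes one vanishing cycle $\delta_i$ to the dual of $H$. By weighted homogeneity,
\begin{equation}\label{eq-vanishing}
\int_{\delta_i}\omega=\alpha_i^{\mu}\cdot(\text{a unit on }\mathcal K).
\end{equation}
Any other period has the form
\begin{equation}\label{eq-periods}
\int_\gamma\omega=h+\sum_i\kappa_i\,(\log\alpha_i)^{\epsilon}\int_{\delta_i}\omega .
\end{equation}
Here $h$ is holomorphic on $\mathcal K$, the $\kappa_i$ are constants, and $\epsilon$ is $1$ if $\mu\in\bbz$ and $0$ otherwise. Indeed, the Picard--Lefschetz formula provides constants $\kappa_i$ that make $h$ single valued. The function $h$ is bounded because $\mu>0$, so it extends across the discriminant. See \cite{AGV} for these local computations.

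We also need the limit Hodge structure of $H$ at $x$ \cite{St2}.
\begin{itemize}
\item If $\mu\in\bbz$, the monodromy is unipotent with logarithm $N=\pm\sum\langle\,\cdot\,,\delta_i\rangle\delta_i$. The image of $N$ has type $(\mu,\mu)$. The kernel of $N$ is the common annihilator of the $\delta_i$, because $\langle Nv,v\rangle=\pm\sum\langle v,\delta_i\rangle^2$ for real $v$.
\item If $\mu\notin\bbz$, the monodromy has finite order and at most one eigenvalue different from $1$. The corresponding eigenspace is concentrated in $\op{gr}_F^{\,n-\lceil\mu\rceil}$.
\end{itemize}

The next lemma says that the order of vanishing in (\ref{eq-vanishing}) survives in every admissible deformation of $V$, whether or not it comes from geometry.

\begin{lem}\label{lem-order}
Let $\cV_k$ carry an admissible filtration. Then $F^n\overline{\cV}_k$ has a generator $\omega_V$ which is single valued in $t$, and for every such generator
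\[
\langle\omega_V,\delta_i\rangle\in t^{\mu}\,\cO_{\Delta_k}\quad\text{for all }i.
\]
\end{lem}
{\bf Proof.} Suppose first that $\mu\in\bbz$, so that we may take $u=t$. Along $t=0$ the map $F^{\mu+1}\oplus(\op{im}N\otimes A_k)\to V\otimes A_k$ is injective modulo $s$, hence injective. The residue of $\nabla_t$ is a multiple of $N$, so transversality gives $NF^p\subset F^{p-1}\cap(\op{im}N\otimes A_k)$. Thus $N$ kills $F^p$ along $t=0$ for $p\geq\mu+2$. For such $p$ we get
\[
\nabla_tF^p\overline{\cV}_k\subset F^{p-1}\overline{\cV}_k,\qquad
\langle F^p\overline{\cV}_k,\delta_i\rangle\subset t\,\cO_{\Delta_k}.
\]
Since $n=2\mu+1$, the derivatives of $\langle\omega_V,\delta_i\rangle$ of orders $0,\dots,\mu-1$ all vanish along $t=0$. This is the claim.

Now suppose that $\mu\notin\bbz$. Then $\overline{\cV}_k$ is a constant flat bundle on the $u$-disk, and the filtration is equivariant for the covering group. Let $p\geq n-\lfloor\mu\rfloor$. The covering group acts trivially on the fiber of $F^p$ at $u=s=0$. So $F^p\overline{\cV}_k$ has a basis of invariant sections. Let $M^p$ be the $\cO_{\Delta_k}$-module of invariant sections. The pairing of $M^p$ with $\delta_i$ is holomorphic in $u$ and has the monodromy of $t^\mu$. Hence it lies in $t^{\mu-\lfloor\mu\rfloor}\cO_{\Delta_k}$.

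If $p>n-\lfloor\mu\rfloor$ and $v\in M^p$, then $t\nabla_tv=\frac1e u\nabla_uv$ lies in $M^{p-1}$ and vanishes along $u=0$. Its coefficients in an invariant basis are therefore divisible by $t$. Thus $\nabla_tM^p\subset M^{p-1}$. It follows that the derivatives of $\langle\omega_V,\delta_i\rangle$ of orders $0,\dots,\lfloor\mu\rfloor$ all lie in $t^{\mu-\lfloor\mu\rfloor}\cO_{\Delta_k}$. This gives the claim. \hfill $\Box$

\section{The main theorems}\label{sec-main}

The implication $(2)\Rightarrow(1)$ of Theorem~\ref{thm-semireg} follows from Lemma~\ref{lem-summand}. So assume (1) and fix compatible admissible filtrations on the $\cV_k$. By Lemma~\ref{lem-transversal} they are transversal for $\nabla_s$. We will prove the following statement by induction on $k$, each deformation lifting the previous one.

\begin{itemize}
\item[$(*_k)$] {\em There is a flat deformation $Y_k\to C_k$ of $g$, equisingular near $D$, such that $\cV_k\to\cH_k$ respects the filtrations when $\cH_k$ is given the Hodge filtration of $Y_k$.}
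\end{itemize}

The statement $(*_0)$ is clear. Assume $(*_k)$.

\subsection{A warmup: the smooth case}\label{ssec-smooth}

Over a small disk in $U$, the family $Y_k$ lifts to $U_{k+1}$ by Lemma~\ref{lem-basic}(c). The lifts form a torsor under the sections of $(R^1g_*T_{Y/C})^G$. The Hodge filtration of a lift is pulled back from a Kuranishi space, so it is transversal for both $\nabla_t$ and $\nabla_s$. Lemma~\ref{lem-discrepancy} therefore attaches a discrepancy $\varphi$ to each lift. Call the lift {\em normalized} if $\varphi(E^n_V)=0$, that is, if $F^n\cV_{k+1}=F^n\cH_{k+1}$.

By Griffiths' formula for the differential of the period map, changing the lift by $\xi$ changes $\varphi$, up to sign, by cup product with $\xi$. So (\ref{eq-torelli}) shows that there is exactly one normalized lift. By Lemma~\ref{lem-basic}(b) it is unique up to a unique isomorphism. The normalized lifts therefore glue to a family over $U_{k+1}$, whose discrepancy $\varphi$ is defined on all of $U$.

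\begin{lem}\label{lem-step}
If the normalized lift extends to an equisingular lift of $Y_k$ near every point of $D$, then $(*_{k+1})$ holds.
\end{lem}
{\bf Proof.} The extensions give a deformation $Y_{k+1}\to C_{k+1}$. Its Hodge filtration is admissible by Lemma~\ref{lem-admissible}, so $\varphi$ is regular along $D$. By Lemma~\ref{lem-flat} it is a morphism of local systems $V\to H$. It kills the line $H^{n,0}\subset V$, and $V$ is irreducible. Hence $\varphi=0$. \hfill $\Box$

\bigskip

If $D$ is empty, this completes the induction.

\subsection{The singular fibers}

Let $x\in D$ and let $\Delta$ be a disk about $x$. We verify the hypothesis of Lemma~\ref{lem-step} for the two kinds of fibers.

\begin{prop}\label{prop-semistable}
If $g$ is of type (I) and $Y_x$ is a reduced divisor with simple normal crossings, then the normalized lift extends equisingularly across $x$.
\end{prop}
{\bf Proof.} Let $\Theta$ be the sheaf of vector fields on $Y_\Delta$ that kill $t$. The obstruction to an equisingular lift of $Y_k$ lies in $H^2(Y_\Delta,\Theta)$. If it vanishes, the equisingular lifts form a torsor under $H^1(Y_\Delta,\Theta)$.

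The sheaf $\Theta$ is dual to $\Omega^1_{Y/\Delta}(\log)$, and $\Omega^n_{Y/\Delta}(\log)=\omega_{Y/\Delta}$ is trivial. Hence $\Theta\cong\Omega^{n-1}_{Y/\Delta}(\log)$. By \cite{St1} the sheaves $R^qg_*\Theta$ are locally free, and
\[
R^1g_*\Theta=\op{Hom}(\overline{E}^{\,n}_H,\overline{E}^{\,n-1}_H).
\]

The obstruction is a section of $R^2g_*\Theta$. It vanishes away from $x$ by Lemma~\ref{lem-basic}(c), so it is zero. Choose an equisingular lift. By Lemmas~\ref{lem-admissible} and \ref{lem-discrepancy} its discrepancy is regular at $x$. The restriction of the discrepancy to $\overline{E}^{\,n}_V=\overline{E}^{\,n}_H$ is therefore a section of $R^1g_*\Theta$. Correcting the lift by this section makes it normalized and keeps it equisingular. \hfill $\Box$

\bigskip

For isolated singularities the difficulty is different. The singular points need not impose independent conditions, so it is not clear in advance that any equisingular lift exists. We will first let the critical values move apart, and then show that normalization brings them back together.

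\begin{prop}\label{prop-nodal}
If $Y_x$ has at most isolated singularities, then the normalized lift extends equisingularly across $x$.
\end{prop}
{\bf Proof.} {\em Step 1: an arbitrary lift.} The family $Y_k$ is induced by a map $\Delta_k\to\mathcal K$. Since $Y_k$ is equisingular and $Y$ is smooth, each $\alpha_i$ pulls back to $t$ times a unit. As $\mathcal K$ is smooth, $Y_k$ has a flat lift $Y'$ over $\Delta_{k+1}$. Every flat lift is again induced from $\mathcal K$, and on it
\begin{equation}\label{eq-critical}
\alpha_i=(t-c_is^{k+1})\cdot(\text{a unit}),\qquad c_i\in\bbc .
\end{equation}
The local equations are weighted homogeneous, so the unit can be absorbed into the coordinates. Hence $Y'$ is equisingular if all the $c_i$ vanish.

Let $\omega'$ be the section of $\cH_{k+1}$ defined by the form $\omega$ on $Y'$. Substitute (\ref{eq-critical}) in (\ref{eq-vanishing}) and (\ref{eq-periods}). The most singular terms are $t^{\mu-1}(\log t)^\epsilon$, and $\mu\geq1$. So $\omega'$ has logarithmic growth.

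Modulo $s$, the Hodge norm of $\omega'$ is bounded away from zero, whereas the norm of a section of $u\overline{\cH}$ tends to zero. Hence $\omega'$ modulo $s^{k+1}$ generates $F^n\overline{\cH}_k=F^n\overline{\cV}_k$. We can therefore choose the single valued generator $\omega_V$ of $F^n\overline{\cV}_{k+1}$ so that
\begin{equation}\label{eq-w}
\omega_V-\omega'=s^{k+1}w .
\end{equation}
The section $w$ has logarithmic growth. By Lemma~\ref{lem-discrepancy} it lies in $F^{n-1}\cH$, and its class in $E^{n-1}_H$ is $\varphi(\omega)$, where $\varphi$ is the discrepancy of $Y'$.

\medskip\noindent
{\em Step 2: normalization.} The flat lifts form a torsor under $\bbh^1(Y_\Delta,\cT)^G$, where $\cT=[T_Y\to g^*T_\Delta]$ is placed in degrees $0$ and $1$. We claim that $\varphi_{|E^n_V}$ comes from this group.

Let $\widetilde Y$ be as in the proof of Lemma~\ref{lem-admissible}. Since $w\in F^{n-1}\overline{\cH}$, it defines a class in $H^1(\widetilde Y,\Omega^{n-1}_{\widetilde Y/\Delta_u}(\log))$. Let $Y^\circ\subset Y_\Delta$ be the complement of the singular points of $Y_x$. Restrict the class to the open set $Y^\circ\times_\Delta\Delta_u$ of $\widetilde Y$, average over the covering group of $\Delta_u\to\Delta$, and take the $\chi$-part. We obtain a class in $H^1(Y^\circ,\Omega^{n-1}_{Y/\Delta})_\chi$ which agrees with $w$ over the punctured disk. By Lemma~\ref{lem-basic}(a) it is the contraction of $\omega$ with a class
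\[
\xi\in H^1(Y^\circ,T_{Y/\Delta})^G=\bbh^1(Y^\circ,\cT)^G .
\]

We extend $\xi$ by Schlessinger's depth argument \cite{Sl}. The terms of $\cT$ are locally free on a manifold of dimension $n+1\geq4$. So the local hypercohomology of $\cT$ at a point vanishes in degrees at most $2$, and $\bbh^1(Y_\Delta,\cT)=\bbh^1(Y^\circ,\cT)$. This proves the claim. Correcting $Y'$ by $\xi$, we obtain a flat lift which is normalized over the punctured disk.

\medskip\noindent
{\em Step 3: equisingularity.} Apply Step 1 to this normalized lift. Now $w$ in (\ref{eq-w}) lies in $F^n\overline{\cH}$, so it is a holomorphic multiple of $\omega$. Thus $\omega'$ is $\omega_V$ times a unit of $\cO_{\Delta_{k+1}}$, and Lemma~\ref{lem-order} gives $\langle\omega',\delta_i\rangle\in t^\mu\cO_{\Delta_{k+1}}$. On the other hand, (\ref{eq-vanishing}) and (\ref{eq-critical}) give
\[
\langle\omega',\delta_i\rangle=(t^\mu-\mu c_is^{k+1}t^{\mu-1})\cdot(\text{a unit}).
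\]
Therefore $c_i=0$ for all $i$, and the lift is equisingular. \hfill $\Box$

\bigskip

The two propositions and Lemma~\ref{lem-step} prove $(*_k)$ for all $k$.

\subsection{Algebraization}\label{ssec-algebraization}

After shrinking $T$, the family $(\cC,\cD)$ is pulled back from an algebraic family of pointed curves $(\cC_P,\cD_P)\to P$ by a holomorphic map $\gamma:T\to P$.

Choose a $G$-linearized very ample line bundle on $Y$ without higher cohomology. By Lemma~\ref{lem-basic}(d) it lifts compatibly to all the $Y_k$, and so do its sections. We get compatible equivariant embeddings $Y_k\subset\bbp^m\times C_k$. By GAGA they define a formal arc, lying over $\gamma$, in the relative Hilbert scheme of $G$-invariant subschemes of $\bbp^m\times\cC_P$ over $P$.

Consider the resulting projective family over $\bbc[[s]]$. At a critical point of $g$ the function $t$ is weighted homogeneous, so it belongs to its Jacobian ideal. By equisingularity, the ideal of $D_k$ is therefore contained, on each $Y_k$, in the Fitting ideal defining the critical locus. Since the family is proper, the same containment holds over $\bbc[[s]]$. So the family is smooth away from the marked sections.

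Let $Q$ be the Zariski closure of the arc in the Hilbert scheme. It is irreducible. It has a smooth dense open subset $Q^\circ$ over which the universal family is smooth away from the marked sections. By Artin's approximation theorem \cite{Ar}, there is a convergent arc in $Q$, lying over $\gamma$, which agrees with the formal arc to any prescribed order. If the order is large, the convergent arc is not contained in $Q\setminus Q^\circ$. After shrinking $T$ it therefore maps $T\setminus\{0\}$ into $Q^\circ$.

The induced family $\cY\to\cC$ is flat near $s=0$ by the fiberwise criterion, and it is smooth over $\cC\setminus\cD$. This proves (2). The $n$-th cohomology of its fibers is a local system on $\cC\setminus\cD$ which has $V$ as a summand at $s=0$, hence at every $s$. Theorem~\ref{thm-semireg} is proven. \hfill $\Box$

\subsection{A reduction: fibers of any dimension}

We now deduce Theorem~\ref{thm-variational}. We use two standard properties of local systems of geometric origin on smooth varieties.

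\begin{itemize}
\item[(G1)] If the pullback of a local system by a dominant map is of geometric origin, then so is the local system. To see this, restrict to a multisection which is finite \'etale over an open set, and push forward.
\item[(G2)] The restriction of a local system of geometric origin to any smooth subvariety is of geometric origin. Indeed, by the decomposition theorem \cite{BBD} the local system is everywhere a summand of $\bigoplus R^i\pi_*\bbc$ for a projective morphism $\pi$. Now use proper base change and a smooth projective hypercovering over the generic point of the subvariety. This shows that the simple constituents of the restriction are of geometric origin. The restriction is semisimple because it underlies a polarizable variation of Hodge structure.
\end{itemize}

We also need the non-abelian theorem of the fixed part, in the following form.

\bigskip
\noindent
{\bf Theorem (\cite[Theorem 1.1]{EK})} {\em Let $(\cC_P,\cD_P)\to P$ be a smooth projective family of pointed curves over an Artin neighborhood $P$. Let $K$ be a polarized integral variation of Hodge structure on one punctured fiber, and suppose that the isomorphism class of $K_\bbq$ has finite orbit under $\pi_1(P)$. Then $K_\bbq$ extends to a polarized variation of Hodge structure over a contractible neighborhood of that point of $P$.}

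\bigskip
\noindent
{\bf Proof of Theorem~\ref{thm-variational}.} Let $P_0$ parameterize a point $s\in S$ together with hypersurfaces, of the same degrees as those defining $C_o$, that cut out a smooth curve in $X_s$ transversal to $B_s$. Choose a finite subset of $C_o$ which contains $C_o\cap B_o$, the branch points of $C\to C_o$, and the images of the critical values of $g$. Let $D$ be its preimage in $C$.

Over a connected \'etale neighborhood $P$ of the point $[C_o]\in P_0$, this finite set extends to disjoint sections, and the cover extends as well. We obtain a family $(\cC_P,\cD_P)\to P$ with fiber $(C,D)$, and a map
\[
\cC^\circ:=\cC_P\setminus\cD_P\longrightarrow X\setminus B .
\]
After shrinking, $P$ is an Artin neighborhood. Two general points of a general fiber $X_s$ lie on a curve of the family. So the map $\cC^\circ\times_P\cC^\circ\to X\times_SX$ is dominant. We write $\bbv$ also for the pullback of $\bbv$ to $\cC^\circ$.

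Let $K\subset R^ng_*\bbc_{|U}$ be the sum of the isotypic components of the Galois conjugates of $V$. It is a sub-variation defined over $\bbq$, hence over $\bbz$. Each conjugate of $V$ extends to $\cC^\circ$, as a conjugate of $\bbv$. So the class of $K$ is fixed by $\pi_1(P)$. By the theorem just quoted and Lemma~\ref{lem-summand}, $V$ remains of type $(p,p)$ along every disk $\gamma:T\to P$ centered at the base point.

Choose $\gamma$ with Zariski dense image and apply the construction of Section~\ref{ssec-algebraization}. The map $Q^\circ\to P$ is dominant. The pullback $q:\cC^\circ_Q\to Q^\circ$ of $\cC^\circ$ carries a smooth projective family. Let ${\mathbb K}$ be the $n$-th cohomology of that family.

On some fiber of $q$, and hence on all of them, the irreducible local system $\bbv$ is a summand of ${\mathbb K}$. So ${\mathbb W}=q_*\mathcal{H}om(\bbv,{\mathbb K})$ is a nonzero local system on $Q^\circ$, and $\bbv\otimes q^*{\mathbb W}$ is a summand of ${\mathbb K}$. On $\cC^\circ_Q\times_{Q^\circ}\cC^\circ_Q$ the local system
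\[
\op{pr}_1^*(\bbv\otimes q^*{\mathbb W})\otimes\op{pr}_2^*(\bbv\otimes q^*{\mathbb W})^\vee
\]
is therefore of geometric origin. Since $\op{End}{\mathbb W}$ contains the constant local system as a summand, so is $\op{pr}_1^*\bbv\otimes\op{pr}_2^*\bbv^\vee$.

By (G1), the local system $\op{pr}_1^*\bbv\otimes\op{pr}_2^*\bbv^\vee$ is of geometric origin on $(X\setminus B)\times_S(X\setminus B)$. Given $s\in S$, choose a point $z\in X_s\setminus B_s$ and restrict to $(X_s\setminus B_s)\times\{z\}$. The restriction is a direct sum of copies of $\bbv_{|X_s\setminus B_s}$, and it is of geometric origin by (G2). \hfill $\Box$

\begin{thebibliography}{BBD}

\bibitem[AGV]{AGV} V. Arnold, S. Gusein-Zade, A. Varchenko, {\em Singularities of differentiable maps II}, Birkh\"auser, 1988.

\bibitem[Ar]{Ar} M. Artin, {\em On the solutions of analytic equations}, Invent. Math. 5 (1968).

\bibitem[BD+]{BD} B. Bakker, K. DeVleming, S. Filipazzi, R. Laza, J. Li, R. Svaldi, C. Wang, J. Zhao, {\em Deformations of fibered Calabi--Yau varieties}, arXiv:2604.14024.

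\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, {\em Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[Bl]{Bl} S. Bloch, {\em Semi-regularity and de Rham cohomology}, Invent. Math. 17 (1972).

\bibitem[CS]{CS} K. Corlette, C. Simpson, {\em On the classification of rank-two representations of quasiprojective fundamental groups}, Compos. Math. 144 (2008).

\bibitem[De1]{De1} P. Deligne, {\em Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES 35 (1968).

\bibitem[De2]{De2} P. Deligne, {\em Un th\'eor\`eme de finitude pour la monodromie}, Progr. Math. 67, Birkh\"auser, 1987.

\bibitem[EK]{EK} H. Esnault, M. Kerz, {\em A non-abelian version of Deligne's Fixed Part Theorem}, arXiv:2408.13910.

\bibitem[EV]{EV} H. Esnault, E. Viehweg, {\em Lectures on vanishing theorems}, Birkh\"auser, 1992.

\bibitem[FL]{FL} R. Friedman, R. Laza, {\em Higher Du Bois and higher rational singularities}, arXiv:2205.04729.

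\bibitem[Gr]{Gr} A. Grothendieck, {\em Un th\'eor\`eme sur les homomorphismes de sch\'emas ab\'eliens}, Invent. Math. 2 (1966).

\bibitem[Ka]{Ka} N. Katz, {\em Rigid local systems}, Princeton University Press, 1996.

\bibitem[KP]{KP} L. Katzarkov, T. Pantev, {\em Nonabelian $(p,p)$ classes}, arXiv preprint, March 1999.

\bibitem[Kw]{Kw} Y. Kawamata, {\em Unobstructed deformations. A remark on a paper of Z. Ran}, J. Algebraic Geom. 1 (1992).

\bibitem[KN]{KN} Y. Kawamata, Y. Namikawa, {\em Logarithmic deformations of normal crossing varieties and smoothing of degenerate Calabi--Yau varieties}, Invent. Math. 118 (1994).

\bibitem[Ko1]{Ko1} J. Koll\'ar, {\em Higher direct images of dualizing sheaves I}, Ann. of Math. 123 (1986).

\bibitem[Ko2]{Ko2} J. Koll\'ar, {\em Lectures on resolution of singularities}, Princeton University Press, 2007.

\bibitem[LL]{LL} Y. H. J. Lam, D. Litt, {\em Algebraicity and integrality of solutions to differential equations}, arXiv:2501.13175.

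\bibitem[LS]{LS} A. Langer, C. Simpson, {\em Rank 3 rigid representations of projective fundamental groups}, arXiv:1604.03252.

\bibitem[Li]{Li} D. Litt, {\em Non-abelian Lefschetz hyperplane theorems}, arXiv:1601.07914.

\bibitem[Pe]{Pe} C. Peters, {\em Rigidity for variations of Hodge structure and Arakelov-type finiteness theorems}, Compositio Math. 75 (1990).

\bibitem[Sl]{Sl} M. Schlessinger, {\em Rigidity of quotient singularities}, Invent. Math. 14 (1971).

\bibitem[Sc]{Sc} W. Schmid, {\em Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).

\bibitem[Si]{Si} C. Simpson, {\em The Hodge filtration on nonabelian cohomology}, Proc. Sympos. Pure Math. 62, Part 2, AMS, 1997.

\bibitem[St1]{St1} J. Steenbrink, {\em Limits of Hodge structures}, Invent. Math. 31 (1976).

\bibitem[St2]{St2} J. Steenbrink, {\em Mixed Hodge structure on the vanishing cohomology}, in Real and complex singularities (Oslo 1976), Sijthoff and Noordhoff, 1977.

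\bibitem[Zu]{Zu} S. Zucker, {\em Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. 109 (1979).

\end{thebibliography}

\end{document}
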